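# Universality of Lyapunov exponents for products of large matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the product of $t$ independent real or complex $N\times N$ matrices with i.i.d. entries. For $t$ proportional to $N$ we prove that the local statistics of the singular values, at the soft edge and throughout the bulk, are those of Brownian motion on the general linear group. Only a finite fourth moment is needed, and it enters through an explicit shift. For entries with a bounded density we compute the Lyapunov exponents away from the hard edge up to $o(1/N)$. With slightly more than four moments, we show that the finite-time exponents are independent Gaussians in the optimal range $t/N\to\infty$. The same holds for the moduli of the eigenvalues when $t/(N\log N)\to\infty$.

## 1. Introduction

Lyapunov exponents describe the growth of a linear evolution driven by random matrices. They can rarely be computed, and the main exception is the product of Ginibre matrices [2, 3]. Akemann, Burda and Kieburg [1] found the fluctuations for $t$ complex Ginibre factors of fixed size $N$. As $t\to\infty$ the finite-time exponents become independent Gaussians, and the moduli of the eigenvalues obey the same law. They also predicted new local statistics in a double scaling limit of $t$ and $N$.

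Much has since been proved for invariant ensembles. Reddy [4] extended the fixed-$N$ results to isotropic factors. The double scaling limit $t\asymp N$ of complex Ginibre products was found by Akemann, Burda and Kieburg [5] and by Liu, Wang and Wang [6], and the eigenvalues were treated in [7]. Hanin and Paouris [8] proved quantitative Gaussian approximations for real Ginibre factors. The closest result to ours is due to Ahn [9]. He showed that, for right unitarily invariant complex factors, the largest singular values at $t\asymp N$ behave like those of Brownian motion on $GL(N,\mathbb C)$. For real Ginibre-type factors he obtained tightness at the edge [10].

Less is known for non-Gaussian independent entries. The global triangular law is universal [11, 12], and the norm of the image of a single vector is asymptotically log-normal [13]. The top exponents concentrate [14], and for smooth densities the gaps between exponents are at least of order $1/N$ [15]. Ahn [9] conjectured that the double scaling limit is universal for i.i.d. entries, both at the edge and in the bulk, and he expected an analogous limit for real matrices. Ahn and Van Peski [16] conjectured that the largest Lyapunov exponents form a picket fence.

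In the present work we prove these conjectures, the last one for entries with a bounded density. We also extend the Gaussian law of [1] to non-Gaussian entries and growing $N$. The exponents at the hard edge are not covered.

The proof shows that the singular values near a given index are determined by a diagonal block of bounded size in the QR decomposition of the product. This block is a product of small matrices close to the identity, and it converges to a diffusion. Several ingredients come from earlier work. The QR recursion underlies [2], and a Haar-distributed initial frame is used in [8]. Diffusion limits for finitely many vectors appear in [17]. Our one-step estimate uses Lindeberg's replacement in the spirit of [18], and its fourth-cumulant correction is related to the one in [19].

Section 2 defines the model and states the results. Section 3 treats the singular values and Section 4 the moduli of the eigenvalues. We conclude in Section 5. The appendices contain two bounds on inverse matrices and the proof of the one-step estimate.

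## 2. Linear time evolution with independent entries

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). In the real case "unitary" and "Hermitian" mean orthogonal and symmetric. Fix an $\mathbb F$-valued random variable $x$ with
$$
\mathbb Ex=0,\qquad \mathbb E|x|^2=1,\qquad \mathbb E|x|^4<\infty,\qquad \mathbb Ex^2=0\ \text{ if }\beta=2. \tag{2.1}
$$
Its fourth cumulant $\kappa=\mathbb E|x|^4-1-2/\beta$ vanishes in the Gaussian case.

Let $X_1,X_2,\dots$ be independent $N\times N$ matrices whose entries are independent copies of $x$, and put $\Pi(t)=X_t\cdots X_1$. Let $s_1(t)\ge\dots\ge s_N(t)$ be the eigenvalues of $\Pi(t)^*\Pi(t)$. Let $z_k(t)$ be the eigenvalues of $\Pi(t)$, ordered by decreasing modulus. The Lyapunov exponents are $\lambda_k=\lim_{t\to\infty}(2t)^{-1}\log s_k(t)$. We write $n_k=N-k+1$, which is the index $b$ of [1], and we fix $p<1$.

To describe the limits, let $Y$ solve the Itô equation $dY=2^{-1/2}\,dB\,Y$ with $Y(0)=I_\ell$. Here $B$ has independent standard $\mathbb F$-valued Brownian entries. Up to a deterministic scalar, $Y$ is Brownian motion on $GL(\ell,\mathbb F)$. The matrix $\mathcal T_\ell(\gamma)=e^{-\ell\gamma/2}Y^*Y$ solves
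$$
d\mathcal T=\mathcal T^{1/2}\,d\mathcal H\,\mathcal T^{1/2},\qquad \operatorname{Var}\operatorname{tr}(A\mathcal H(\gamma))=\tfrac{2\gamma}{\beta}\operatorname{tr}A^2, \tag{2.2}
$$
with a Hermitian Brownian motion $\mathcal H$. Let $\vartheta^{(\ell)}_1(\gamma)\ge\dots\ge\vartheta^{(\ell)}_\ell(\gamma)$ be its eigenvalues.

**Theorem 1 (double scaling limit).** *Assume only (2.1). In the sense of finite-dimensional distributions in $i$ and $\gamma>0$, the limits*
$$
\xi_i(\gamma)=\lim_{\ell\to\infty}\big(\log\vartheta_i^{(\ell)}(\gamma)-\log\ell\big),\qquad
\zeta_i(\gamma)=\lim_{L\to\infty}\big(\log\vartheta^{(2L+1)}_{L+1+i}(\gamma)+L\gamma\big)
$$
*exist for $i\ge1$ and $i\in\mathbb Z$, respectively. In the same sense, as $N\to\infty$:*

*(a) Edge. With $t=\lfloor\gamma N\rfloor$,*
$$
\log s_i(t)-(t+1)\log N\ \Rightarrow\ \xi_i(\gamma).
$$

*(b) Bulk. If $k=k(N)\to\infty$, $k\le pN$ and $t=\lfloor\gamma n_k\rfloor$, then*
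$$
\log s_{k+i}(t)-t\log n_k-\log\frac{n_k}{k}+\frac{\kappa kt}{N^2}\ \Rightarrow\ \zeta_i(\gamma).
$$

Discrete entries such as $\pm1$ are allowed. Complex Ginibre matrices are a special case, so for $\beta=2$ the limits are those of [5, 6, 9], up to their centering conventions. For $k\asymp N$ and $\kappa\ne0$, the shift $\kappa kt/N^2$ has the order of the level spacing and cannot be dropped.

**Theorem 2 (Lyapunov exponents).** *Assume (2.1) and that $x$ has a bounded density on $\mathbb F$. Uniformly in $k\le pN$,*
$$
2\lambda_k=\mu_k+o(1/N),\qquad \mu_k:=\psi\Big(\frac{\beta n_k}{2}\Big)+\log\frac2\beta-\frac{\kappa k}{N^2},
$$
*where $\psi$ is the digamma function. In particular $2n_k(\lambda_k-\lambda_{k+1})\to1$ uniformly.*

**Theorem 3 (Gaussian law).** *Assume in addition that $\mathbb E|x|^{4+\delta}<\infty$ for some $\delta>0$. Let $N\to\infty$ and $t/N\to\infty$. Fix $r$, and let $k_1<\dots<k_r\le pN$ depend arbitrarily on $N$. Then the variables*
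$$
\frac{\log s_k(t)-2t\lambda_k-\log(n_k/k)}{\sqrt{2t/(\beta n_k)}},\qquad k=k_1,\dots,k_r,
$$
*converge to independent standard Gaussians. If $t/(N\log N)\to\infty$, then the variables*
$$
\frac{\log|z_k(t)|^2-2t\lambda_k}{\sqrt{2t/(\beta n_k)}}
$$
*differ from them by $o_P(1)$.*

There is no upper bound on $t$. The condition $t/N\to\infty$ is necessary. Indeed, for $t\asymp N$ Theorem 1 gives ordered limits with a common centering, and these cannot be independent Gaussians.

Below, $C$ and $c$ are positive constants independent of $N$, $t$ and the indices. The symbols $O_P$ and $o_P$ refer to bounds in probability. We increase $p$ slightly when needed, and $M_{[j]}$ denotes the first $j$ columns of a matrix $M$.

## 3. Lyapunov exponents from singular values

Let $Q(0)$ be Haar unitary and independent of the factors. The successive QR decompositions $X_tQ(t-1)=Q(t)R^{(t)}$, with nonnegative diagonals, give
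$$
\Pi(t)Q(0)=Q(t)R(t),\qquad R(t)=R^{(t)}\cdots R^{(1)}.
$$
A *window* is an interval of indices $W=(a,b]$, and $R_W$ is the corresponding diagonal block. By triangularity, $R(t)_W=R^{(t)}_W\cdots R^{(1)}_W$.

In Subsection 3.1 we recover singular values from a window, and in Subsection 3.2 we describe one factor $R_W^{(t)}$. Subsections 3.3 and 3.4 combine these results.

### 3.1. Reduction to a finite window

Let $A$ be a fixed positive definite matrix with eigenvalues $s_1\ge\dots\ge s_N$, and let $O$ be Haar unitary. Write $O^*AO=R^*R$ with $R$ upper triangular, and put
$$
r_j=\frac{n_j}{j}R_{jj}^2 .
$$
The first lemma says that a separation of the $r_j$ forces a separation of the eigenvalues.

**Lemma 4.** *For every $\delta>0$ there is $K$ with the following property. For all $N$, $A$, $y>0$ and $1\le j<j'\le N$, with $J=j'-j$, outside an event of probability $\delta$ the inequalities $r_j\ge KJy$ and $r_{j'}\le y/(KJ)$ imply*
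$$
s_j>y>s_{j'},\qquad \sum_i\min(s_i/y,\,y/s_i)\le KJ .
$$

*Proof.* Call $\chi=\sum w_i|g_i|^2$ a *Gaussian average* if the $g_i$ are independent standard Gaussians, $w_i\ge0$ and $\sum w_i=1$. Then $\mathbb E\chi=1$. Since $\mathbb Ee^{-u\chi}\le(1+2u)^{-1/2}$, we also have $\mathbb P(\chi\le\delta^2)\le2\delta$.

Take $A$ diagonal, and obtain $O$ from a Ginibre matrix $\Gamma=OR_\Gamma$. Put $M_j=\Gamma_{[j]}^*A\Gamma_{[j]}$ and $m_j=\operatorname{tr}M_j^{-1}$. Then $(M_j^{-1})_{jj}=(R_{jj}(R_\Gamma)_{jj})^{-2}$, and $(R_\Gamma)_{jj}^2/n_j$ is a Gaussian average. By unitary invariance of $M_j$, the variable $j(M_j^{-1})_{jj}/m_j$ is distributed as a ratio of two Gaussian averages, conditionally on the spectrum of $M_j$. Hence, uniformly in all parameters,
$$
\log(r_jm_j)=O_P(1). \tag{3.1}
$$

Let $P_i^{(j)}$ be the diagonal entries of the projection onto the range of $A^{1/2}\Gamma_{[j]}$. They increase with $j$, and $\sum_iP_i^{(j)}=j$. Let $j<N$, let $h^*$ be row $i$ of $\Gamma_{[j]}$, and put
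$$
M'=M_j-s_ihh^*,\qquad m'=\operatorname{tr}M'^{-1},\qquad \chi_{ij}=h^*M'^{-1}h/m'.
$$
Given $M'$, the variable $\chi_{ij}$ is a Gaussian average. With $f(u)=u/(1+u)$ we have $P_i^{(j)}=f(s_i\chi_{ij}m')$. Since $M'\le M_j\le(1+s_i\chi_{ij}m')M'$,
$$
f(s_i\chi_{ij}m_j)\le P_i^{(j)}\le s_i\chi_{ij}m_j . \tag{3.2}
$$
For $j=N$ the lower bound holds with $\chi_{iN}=1$.

Let $I=\{i:s_i\le y\}$ and $\sigma=\sum_Is_i/y$. By Markov's inequality, two statements hold with probability at least $1-5\delta$:

- $\sum_Is_i\chi_{ij}/y\le\sigma/\delta$;
- the indices with $\chi_{ij'}>\delta^2$ carry at least half of $\sigma$.

Suppose also that $m_{j'}\ge1/y$ and $m_j\le\delta^3/(16Jy)$. For large $K$ this follows from the hypotheses and (3.1), outside an event of probability $\delta$. Then (3.2) and the concavity of $f$ give
$$
\sum_IP_i^{(j')}\ge\frac{\sigma\delta^2}4,\qquad \sum_IP_i^{(j)}\le\frac{\sigma\delta^2}{16J}.
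$$
These sums differ by at most $J$. Hence $\sigma\le16J/(3\delta^2)$ and $\sum_IP_i^{(j)}\le1/3$. The complement of $I$ therefore has at least $j-1/3$ elements, so $s_j>y$.

Replacing $A$ by $A^{-1}$ and reversing the columns of $O$ replaces $r_j$ by $1/r_{N+1-j}$. This gives $s_{j'}<y$ and the bound on $\sum_{s_i\ge y}y/s_i$. Finally we rename $\delta$. ∎

The second lemma says that passing to a corner only rescales a separated eigenvalue. Let $c_1\ge\dots\ge c_b$ be the eigenvalues of the leading $b\times b$ corner of $O^*AO$.

**Lemma 5.** *Let $k\le b$, $h=b-k+1$ and $n=N-k+1$. Suppose that*
$$
\sum_i\min(s_i/s_k,\,s_k/s_i)\le K. \tag{3.3}
$$
*If $h$ is large and $h/\sqrt n$ is small, in terms of $K$ and $\delta$ only, then $|\log(nc_k/(hs_k))|\le\delta$ with probability at least $1-\delta$.*

*Proof.* Take $A$ diagonal and let $\Gamma$ be an $N\times b$ Gaussian matrix. The $c_i$ are the min-max values of $v^*\Gamma^*A\Gamma v/|\Gamma v|^2$.

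For the upper bound, restrict $v$ to the kernel of the first $k-1$ rows. The other rows then form an $n\times h$ Gaussian matrix $\Gamma'$. With $A'=\operatorname{diag}(s_k,\dots,s_N)$, second moments give
$$
\|A'^{1/2}(\Gamma'\Gamma'^*-h)A'^{1/2}\|_{HS}=O_P(\sqrt h\,Ks_k),\qquad \|\Gamma'^*\Gamma'-n\|_{HS}=O_P(h\sqrt n).
$$
Hence $c_k\le(hs_k/n)\big(1+O_P(K/\sqrt h+h/\sqrt n)\big)$.

For the lower bound, let $\Gamma_1$ consist of the first $k$ rows and $\Gamma_2$ of the others. Put $D=\operatorname{diag}(s_1,\dots,s_k)$ and $Z=\Gamma_1^*(\Gamma_1\Gamma_1^*)^{-1}D^{-1/2}$. Testing on the $k$-dimensional range of $Z$ gives
$$
1/c_k\le1/s_k+\|\Gamma_2Z\|^2\le1/s_k+n\|Z^*Z\|+O_P(\sqrt n\operatorname{tr}Z^*Z).
$$
Each $2\times2$ principal submatrix of $(\Gamma_1\Gamma_1^*)^{-1}$ is the inverse of a Wishart matrix with $h+1$ degrees of freedom. So every entry of $(\Gamma_1\Gamma_1^*)^{-1}-I/h$ has second moment $O(h^{-3})$. It follows that
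$$
\|Z^*Z-D^{-1}/h\|_{HS}=O_P(Kh^{-3/2}/s_k),\qquad \operatorname{tr}Z^*Z=O_P(K/(hs_k)).
$$
Therefore $1/c_k\le(n/(hs_k))\big(1+O_P(K/\sqrt h+h/\sqrt n)\big)$. ∎

### 3.2. A single time step

Fix a bounded number of windows in $[1,pN]$, each of bounded length. For a unitary $Q$ with columns $v_j$, we measure the failure of delocalization by
$$
\Delta(Q)=\max_{W=(a,b]}\Big\{\max_\alpha\Big|(Q_{[b]}Q_{[b]}^*)_{\alpha\alpha}-\frac bN\Big|+\max_{j\in W}\Big(\|v_j\|_\infty+\frac{|\mathbf 1^*v_j|}{\sqrt N}\Big)\Big\}\le3,
$$
where $\mathbf 1=(1,\dots,1)^T$. Put
$$
\eta_N=N^{-1/2}+\mathbb E\big[|x|^4\min(1,|x|/\sqrt N)\big],\qquad \varepsilon_N=\eta_N^{1/8}.
$$
Then $\varepsilon_N\to0$. With $4+\delta$ moments, $\varepsilon_N\le CN^{-c}$.

The triangular factor $R^\circ$ of a Ginibre matrix has independent entries. They are standard Gaussian above the diagonal, and $\beta(R^\circ_{jj})^2\sim\chi^2_{\beta n_j}$. For $W=(a,b]$ put $\widetilde R_W=e^{-\kappa b/(2N^2)}R^\circ_W$.

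**Proposition 6.** *Let $Q$ be any unitary matrix, and let $XQ=Q'R$ be the QR decomposition. Let $\varphi$ be a smooth function of the blocks, defined on triangular matrices with positive diagonal.*

1. *$\mathbb E\Delta(Q')\le C\varepsilon_N$.*
2. *If $\varphi$ has compact support, then*
$$
\big|\mathbb E\varphi\big((R_W/\sqrt N)_W\big)-\mathbb E\varphi\big((\widetilde R_W/\sqrt N)_W\big)\big|\le C\,\frac{\varepsilon_N+\Delta(Q)}{N}.
$$
*The constant depends on $\varphi$ only through its support and its $C^6$ norm.*
3. *If $x$ has a bounded density and $|\varphi((M_W)_W)|\le C\max_W(\|M_W\|+\|M_W^{-1}\|)^{1/2}$, then the same holds with the bound $C(\varepsilon_N+\Delta(Q))^{1/2}/N$.*

The proof is in Appendix B. By part 1, a single step delocalizes any frame, so the error in part 2 is $o(1/N)$ on average.

### 3.3. Double scaling limit

We prove Theorem 1. Put $n=n_k$ in case (b), and put $n=N$, $k=1$ in case (a).

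*The window converges to a diffusion.* Let $W=(a,b]$ have fixed length $\ell$ and a fixed position relative to $k$. Write
$$
(N-a)^{-1/2}e^{\kappa b/(2N^2)}R_W^{(s)}=I+\Xi_s .
$$
Let $\widehat\Xi_s$ be $\Xi_s$ multiplied by a smooth cutoff that equals $1$ near $\Xi_s=0$. We apply Proposition 6(2) to the cutoff, to the entries of $\widehat\Xi_s$, to their pairwise products, and to $\|\widehat\Xi_s\|_{HS}^4$. The conditional expectations agree with their Ginibre values up to $C(\varepsilon_N+\Delta(Q(s-1)))/N$. By Proposition 6(1), the sum of these errors over $s\le\gamma n$ tends to zero in $L^1$.

Thus $\widehat\Xi_s=\Xi_s$ for all these $s$, with probability tending to one. By the martingale functional central limit theorem, $\sum_{s\le\gamma n}\widehat\Xi_s$ converges to the same triangular Brownian motion with drift $\Xi(\gamma)$ as in the Ginibre case.

The expected quadratic variation of the martingale part and the total variation of the drift are bounded. Under these conditions the solutions of linear stochastic equations converge together with their driving processes [20]. So $(I+\Xi_{\lfloor\gamma n\rfloor})\cdots(I+\Xi_1)$ converges to the solution of $d\mathcal R=d\Xi\,\mathcal R$, $\mathcal R(0)=I$.

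The law of $R^\circ$ identifies the limit. The entries of $\Xi$ above the diagonal are standard Brownian motions, and
$$
\log\mathcal R_{ii}^2=\sqrt{2/\beta}\,B_i(\gamma)-(i-1+1/\beta)\gamma
$$
with independent real Brownian motions $B_i$. By Itô's formula, $\mathcal R^*\mathcal R$ solves (2.2). Let $\theta_1\ge\dots\ge\theta_\ell$ be the eigenvalues of $R(t)_W^*R(t)_W$. We have shown that, jointly in $i$ and $\gamma$,
$$
\log\theta_i-t\log(N-a)+\kappa kt/N^2\ \Rightarrow\ \log\vartheta_i^{(\ell)}(\gamma). \tag{3.4}
$$
Moreover, for fixed $J$ with $k+J\ge1$,
$$
\log R(t)_{k+J,k+J}^2-\nu\ \Rightarrow\ \mathcal N\big(-(J+1/\beta)\gamma,\ 2\gamma/\beta\big),\qquad \nu:=t\log n-\kappa kt/N^2 . \tag{3.5}
$$

*The spectrum is separated.* We condition on the factors and use Subsection 3.1 with $A=\Pi(t)^*\Pi(t)$ and $O=Q(0)$. For discrete entries $A$ may be singular. By Lemma A.1, however, the first $b$ diagonal entries of $R(t)$ are positive with probability tending to one. Adding a sufficiently small $N$-dependent multiple of $I$ to $A$ then changes the logarithms of $R_{jj}$, $s_j$, $c_j$ ($j\le b$) and $\theta_i$ by $o_P(1)$. So we may assume that $A>0$.

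Given $\delta$, take $K$ from Lemma 4 and put $y=(n_k/k)e^{\nu-\gamma J/2}$. The factor $n_j/j$ decreases in $j$. So by (3.5), for a large fixed $J$, the hypotheses of the lemma hold for the pair $(k,k+J)$ with probability at least $1-\delta$. Its conclusion gives
$$
\sum_{i\ge k}s_i/s_k\le J+KJ .
$$
The pair $(k-J,k)$ gives the same bound for $\sum_{i\le k}s_k/s_i$. That bound is trivial if $k\le J$. Thus the sum in (3.3) is $O_P(1)$. The same argument applies at each fixed index $k+i$.

Now let $A_b$ be the leading $b\times b$ corner of $O^*AO$. It is unitarily invariant, and its triangular factor has the same diagonal entries $R_{jj}$. The argument above, with $N$ replaced by $b$, shows that the sum in (3.3) is also $O_P(1)$ for the eigenvalues $c_i$ of $A_b$. This bound does not depend on $b$ once $b-k$ is large.

*The window determines the singular values.* At the edge take $W=(0,\ell]$, so that $\theta_i=c_i$. By Lemma 5,
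$$
\log s_i-\log N-(\log\theta_i-\log\ell)\to0 \tag{3.6}
$$
in probability, when first $N\to\infty$ and then $\ell\to\infty$.

In the bulk take $W=\{k-L,\dots,k+L\}$. The matrix $(R_W^*R_W)^{-1}$ is the lower right corner of the unitarily invariant matrix $A_b^{-1}$. We apply Lemma 5 first to $A$ and then to $A_b^{-1}$. The second application uses $k\to\infty$. We obtain
$$
c_{k+i}\sim s_{k+i}\,\frac{L+1-i}{n_k-i},\qquad \frac1{\theta_{L+1+i}}\sim\frac1{c_{k+i}}\,\frac{L+1+i}{k+i}.
$$
Here the ratios tend to one in probability when first $N\to\infty$ and then $L\to\infty$. In that order of limits,
$$
\log s_{k+i}-\log(n_k/k)-\log\theta_{L+1+i}\to0. \tag{3.7}
$$
For this window, $t\log(N-a)=t\log n_k+L\gamma+o(1)$.

Fix finitely many pairs $(i,\gamma)$, and let $V_N$ be the vector of left-hand sides in Theorem 1. Let $V_{N,L}$ be its window approximation from (3.6) or (3.7). By (3.4), $V_{N,L}$ converges in law, as $N\to\infty$, to the corresponding vector $V^{(L)}$ in the definition of $\xi$ or $\zeta$. By (3.6) and (3.7), the Prokhorov distance satisfies
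$$
\lim_{L\to\infty}\limsup_{N\to\infty}d(V_N,V_{N,L})=0 .
$$
Hence the laws of $V^{(L)}$ form a Cauchy sequence. They converge, and $V_N$ has the same limit. This proves Theorem 1. ∎

### 3.4. Large $t$ limit

From now on $x$ has a bounded density. Put $\rho_j(s)=\log(R^{(s)}_{jj})^2$ and $d_j(Q)=\mathbb E[\rho_j(1)\mid Q(0)=Q]$. Let $\omega(Q)=(\varepsilon_N+\Delta(Q))^{1/2}$. Conditionally on $Q(0)=Q$, Proposition 6(3) gives
$$
d_j=\mu_j+O\Big(\frac\omega N\Big),\qquad \operatorname{Cov}(\rho_i,\rho_j)=\frac{2\delta_{ij}}{\beta n_j}+O\Big(\frac\omega N\Big),\qquad \mathbb E(\rho_j-d_j)^4=O\Big(\frac1N\Big). \tag{3.8}
$$
Also $\mathbb E[\omega(Q(s))\mid Q(s-1)]\le C\varepsilon_N^{1/2}$.

*The exponents.* Write $\Pi(t)=U\Sigma V^*$. Then
$$
R(t)_{jj}\ge\sigma_{\min}(\Pi(t)Q(0)_{[j]})\ge\sqrt{s_j}\,\big/\,\|(V_{[j]}^*Q(0)_{[j]})^{-1}\| .
$$
The same argument for $\Pi(t)^{-*}$, with the columns reversed, gives a corresponding upper bound. If $Q(0)$ is obtained from a Ginibre matrix $\Gamma$, the last norm is at most $\|\Gamma\|\,\|(V_{[j]}^*\Gamma_{[j]})^{-1}\|$. Lemma A.2 therefore gives
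$$
\mathbb E\big(R(t)_{jj}^2/s_j(t)\big)^{\pm1/8}\le N^C . \tag{3.9}
$$
Since $\log\|X^{\pm1}\|$ is integrable, $t^{-1}\mathbb E\log s_j(t)\to2\lambda_j$. Hence
$$
2\lambda_j=\lim_{t\to\infty}\frac1t\sum_{s<t}\mathbb Ed_j(Q(s))=\mu_j+O(\varepsilon_N^{1/2}/N).
$$
This proves Theorem 2. ∎

*Loss of memory.* Take the window $\{j,j+1\}$ and put $\Lambda=e^{\theta(\rho_{j+1}-\rho_j)}$ with $\theta=1/16$. By Proposition 6(3), for large $N$,
$$
\mathbb E\Lambda=1-\frac{\theta-2\theta^2/\beta}{n_j}+O\Big(\frac\omega N\Big)\le1-\frac cN+\frac{C_1\Delta(Q)^{1/2}}N,\qquad \mathbb E\Lambda^2\le C .
$$
Put $\Psi=1+2C_1\Delta^{1/2}/N$. The Cauchy–Schwarz inequality and Proposition 6(1) give $\mathbb E[\Lambda\Psi(Q')]\le(1-c/2N)\Psi(Q)$. We iterate this bound, and then use (3.9) and Hölder's inequality. For some $\theta_0>0$ we obtain
$$
\mathbb E\big(s_{j+1}(t)/s_j(t)\big)^{\theta_0}\le N^Ce^{-ct/N}. \tag{3.10}
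$$

We need a deterministic fact. Let $M=U\Sigma V^*$ have singular values $\sigma_i$, and let $Z$ be an $N\times j$ matrix. Put $\operatorname{vol}Z=\det(Z^*Z)^{1/2}$ and
$$
\epsilon=(\sigma_{j+1}/\sigma_j)\,\|Z\|\,\|(V_{[j]}^*Z)^{-1}\| .
$$
In the basis $U$, the range of $MZ$ is the graph of a matrix of norm at most $\epsilon$. Measuring the distance of subspaces by the norm of the difference of their projections, we get
$$
\operatorname{dist}(\operatorname{ran}MZ,\operatorname{ran}U_{[j]})\le\epsilon,\qquad 1\le\frac{\operatorname{vol}(MZ)}{\sigma_1\cdots\sigma_j|\det V_{[j]}^*Z|}\le(1+\epsilon^2)^{j/2}. \tag{3.11}
$$
Apply this with $M=X_t\cdots X_2$ and $Z=X_1Q_{[j]}$, and use (3.10) and Lemma A.2. For some $\theta_1\in(0,1/4)$ and any two fixed $j$-dimensional subspaces $E,E'$,
$$
\mathbb E\operatorname{dist}(\Pi(t)E,\Pi(t)E')^{\theta_1}\le N^Ce^{-ct/N}. \tag{3.12}
$$

If $\operatorname{dist}(E,E')=u$, there is a unitary $O$ with $OE=E'$ and $\|O-I\|\le2u$. Since $XO=(XOX^{-1})X$, the volume expansions of $X$ on $E$ and $E'$ differ by a factor of at most $(1+2u\|X\|\|X^{-1}\|)^N$. Their expected logarithms thus differ by at most $N^Cu^{\theta_1}$. The function $d_j$ is twice the difference of two such expected logarithms, in dimensions $j$ and $j-1$.

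Let $\mathcal P$ be the Markov operator of $Q(t)$. By (3.12), the oscillation of $\mathcal P^td_j$ is at most $N^Ce^{-ct/N}$. The intervals spanned by the values of these functions are nested, and they shrink to $2\lambda_j$. For $t\ge1$ we also have $\|\mathcal P^td_j-2\lambda_j\|_\infty\le C\varepsilon_N^{1/2}/N$. Under the hypotheses of Theorem 3, therefore,
$$
\sum_{t\ge0}\|\mathcal P^td_j-2\lambda_j\|_\infty\le C\varepsilon_N^{1/2}\log N+o(1)=o(1).
$$

*The Gaussian law.* Since $\|d_j-2\lambda_j\|_\infty\le C/N$, expanding the square gives
$$
\mathbb E\Big(\sum_{s<t}\big(d_j(Q(s))-2\lambda_j\big)\Big)^2=o(t/N).
$$
The rest of $\log R(t)_{jj}^2-2t\lambda_j$ is the martingale $\sum_{s\le t}\big(\rho_j(s)-d_j(Q(s-1))\big)$. By (3.8), the conditional covariances of these martingales are $2t\delta_{ij}/(\beta n_j)+o(t/N)$ in $L^1$. The sum of the fourth moments of the increments is $O(t/N)=o((t/N)^2)$. The martingale central limit theorem gives, for distinct indices $j$ and *uniformly in the initial frame*,
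$$
\frac{\log R(t)_{jj}^2-2t\lambda_j}{\sqrt{2t/(\beta n_j)}}\ \Rightarrow\ \text{independent standard Gaussians}. \tag{3.13}
$$

To pass to singular values, fix $u\in\mathbb R$ and put $y=(n_k/k)\exp(2t\lambda_k+u\sqrt{t/N})$. By Theorem 2 and (3.13), $r_{k+1}/y\to0$ and $r_{k-1}/y\to\infty$ in probability. Apply Lemma 4 to the pairs $(k,k+1)$ and $(k-1,k)$. Outside an event of probability $2\delta+o(1)$,
$$
r_k\ge Ky\ \Longrightarrow\ s_k>y,\qquad\qquad r_k\le y/K\ \Longrightarrow\ s_k<y .
$$
For $k=1$ the second implication follows instead from $s_1\le\operatorname{tr}A=O_P(r_1)$. Letting $u$ run over a fine finite grid, we get
$$
\log s_k(t)=\log R(t)_{kk}^2+\log(n_k/k)+o_P(\sqrt{t/N}). \tag{3.14}
$$
Together with (3.13), this proves the first part of Theorem 3. ∎

## 4. Lyapunov exponents from the moduli of the eigenvalues

We prove the second part of Theorem 3. Choose $\tau$ with $N\log N\ll\tau\ll t$. Call a quantity *tame* if it is $O_P(N^C)$ for some $C$, and *negligible* if it is $O_P(N^{-C})$ for every $C$. We write $\sim$ when a ratio tends to one in probability. Fix $j\in\{k-1,k\}$ with $j\ge1$. By (3.10), $\sigma_{j+1}/\sigma_j$ is negligible for any product of at least $\tau$ factors.

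Write $\Pi(t-1)=U\Sigma V^*$. Then $\Pi(t)$ is similar to $M\Sigma$, where $M=V^*X_tU$. The matrix $M$ is tame. By Lemma A.2, so is the inverse of its leading $j\times j$ corner $M_{11}$.

Put $\varrho=\sqrt{\sigma_j\sigma_{j+1}}$, $\Sigma_+=\max(\Sigma/\varrho,1)$ and $\Sigma_-=\min(\Sigma/\varrho,1)$. Let $P$ project onto the first $j$ coordinates. For $|w|=1$,
$$
M\Sigma-\varrho w=\varrho\,(M\Sigma_--w\Sigma_+^{-1})\,\Sigma_+ .
$$
The bracket differs negligibly from the block triangular matrix $MP-w(I-P)$, whose inverse is tame. Hence, uniformly in $w$,
$$
\det(M\Sigma-\varrho w)\sim(-\varrho w)^{N-j}\sigma_1\cdots\sigma_j\det M_{11}.
$$
By the argument principle, exactly $j$ eigenvalues have modulus larger than $\varrho$. Jensen's formula then gives
$$
|z_1\cdots z_j|\sim\sigma_1\cdots\sigma_j\,|\det V_{[j]}^*X_tU_{[j]}|. \tag{4.1}
$$

Let $\widetilde V$ be the right singular basis of $\Pi(\tau)$, and let $\widetilde U$ be the left singular basis of $X_{t-1}\cdots X_{t-\tau}$. By (3.11), the ranges of $U_{[j]}$ and $\widetilde U_{[j]}$ are negligibly close to the images of a Haar subspace under the respective products. By (3.12) for the last $\tau$ factors, these two images are negligibly close to each other. The same argument for the adjoints compares $V_{[j]}$ with $\widetilde V_{[j]}$.

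Both $V_{[j]}^*X_tU_{[j]}$ and $V_{[j]}^*Q(0)_{[j]}$ have tame inverses. So (4.1) and two uses of (3.11) give
$$
\frac{|z_1\cdots z_j|}{\operatorname{vol}(\Pi(t-1)Q(0)_{[j]})}\sim\frac{|\det\widetilde V_{[j]}^*X_t\widetilde U_{[j]}|}{|\det\widetilde V_{[j]}^*Q(0)_{[j]}|}\sim\frac{\operatorname{vol}(\Pi(\tau)X_t\widetilde U_{[j]})}{\operatorname{vol}(\Pi(\tau)Q(0)_{[j]})}.
$$
Divide the relation for $j=k$ by the one for $j=k-1$, which is trivial if $k=1$. With $\widehat R$ the triangular factor of $\Pi(\tau)X_t\widetilde U$, we find
$$
\log|z_k|^2-\log R(t-1)_{kk}^2=\log\widehat R_{kk}^2-\log R(\tau)_{kk}^2+o_P(1).
$$
The frame $\widetilde U$ is independent of the $\tau+1$ factors acting on it. By the uniformity in (3.13), the right-hand side is $2\lambda_k+O_P(\sqrt{\tau/N})$. By (3.8), $\rho_k(t)=2\lambda_k+o_P(1)$. Therefore
$$
\log|z_k(t)|^2=\log R(t)_{kk}^2+o_P(\sqrt{t/N}).
$$
Comparison with (3.14) completes the proof of Theorem 3. ∎

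## 5. Conclusions

The Gaussian law of [1], and the double scaling limit predicted there, hold for real and complex matrices with independent entries, at the soft edge and in the bulk. To the order considered, the law of the entries changes the exponents only through the drift $-\kappa k/(2N^2)$.

Three questions are not settled here:

- **The hard edge $k/N\to1$.** The one-step estimate uses a uniformly bounded inverse covariance matrix, which is not available there.
- **The regime $t\ll N$.** Sine and Airy statistics are expected, and the window would have to grow with $N$.
- **The eigenvalues for $N\lesssim t\lesssim N\log N$.** We expect the Gaussian law for their moduli whenever $t\gg N$. The polynomial factors in (3.10) and (3.12) cost us a logarithm.

## Appendix A. Two bounds on inverse matrices

**Lemma A.1.** *Let $Q$ be an $N\times b$ isometry with $b\le pN$. Take at least $N-2$ independent vectors $\mathbf x_i\in\mathbb F^N$, whose entries are independent and satisfy (2.1) with bounded fourth moments. Put $y_i=Q^*\mathbf x_i$. Then $N^{-1}\sum y_iy_i^*\ge cI$ with probability at least $1-Ce^{-cN}$.*

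*Proof.* Fix $p<p_1<1$ and a small $u>0$. Let $S_1=N^{-1}\sum_{i\le p_1N}y_iy_i^*$ and $m=N^{-1}\operatorname{tr}(S_1+u)^{-1}$. Put $q_i=N^{-1}y_i^*(S_1^{(i)}+u)^{-1}y_i$, where $S_1^{(i)}$ omits $y_i$. The Sherman–Morrison formula gives
$$
\sum_{i\le p_1N}\frac{q_i}{1+q_i}=\operatorname{tr}S_1(S_1+u)^{-1}\le b .
$$
Since $\mathbb E|q_i-m|\le C/(u\sqrt N)$, we get $\mathbb E[m/(1+m)]\le p/p_1+o(1)$. Changing one vector changes $m$ by at most $2/(uN)$. By McDiarmid's inequality, $m\le C_0$ with probability $1-e^{-cN}$ for large $N$, where $C_0$ does not depend on $u$.

Condition on such an $S_1$. It remains to treat $\mathcal K=\{v:|v|=1,\ v^*S_1v\le u\}$. We use the remaining $N_2\ge cN$ vectors and Mendelson's small-ball method [21]. On $\mathcal K$ we have $v^*(S_1+u)v\le2u$. So, for independent signs $\epsilon_i$,
$$
\mathbb E\sup_{v\in\mathcal K}\Big|\sum\epsilon_iy_i^*v\Big|\le\sqrt{2uN_2Nm}\le C\sqrt u\,N .
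$$
By the Paley–Zygmund inequality, $\mathbb E\min(1,|\operatorname{Re}y_i^*v|)\ge c_1$ for unit $v$. For small $u$, symmetrization, contraction and McDiarmid's inequality give
$$
\inf_{v\in\mathcal K}\sum\min(1,|\operatorname{Re}y_i^*v|)\ge c_1N_2/2
$$
with probability $1-e^{-cN}$. The Cauchy–Schwarz inequality finishes the proof. ∎

**Lemma A.2.** *If $x$ has a bounded density and $V,Q$ are $N\times j$ isometries, then $\mathbb E\|(V^*XQ)^{-1}\|^{3/4}\le N^C$.*

*Proof.* We use the rank-one argument of the fractional moment method [22]. Put $M=V^*XQ$. Its determinant is a nonzero polynomial, affine in each entry $X_{i\alpha}$. Hence $(QM^{-1}V^*)_{\alpha i}=\partial\log\det M/\partial X_{i\alpha}$ equals $0$ or $1/(X_{i\alpha}-w)$, with $w$ independent of $X_{i\alpha}$. It exceeds $u\ge1$ in modulus with probability at most $C/u$. So $\mathbb P(\|M^{-1}\|>Nu)\le CN^2/u$. ∎

## Appendix B. Proof of Proposition 6

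We write the proof for one window $W=(a,b]$. For several windows, $H$ and $D$ below become tuples. The linear term in (B.4) is then a sum over the windows, and all other terms obey the same bounds.

Write $Q$ for $Q_{[b]}$. Let $\mathbf x_i^*$ be the rows of $X$, and put $y_i=Q^*\mathbf x_i$, $S=N^{-1}\sum y_iy_i^*$ and $G=S^{-1}$. The block $H=G_W$ equals $N(R_W^*R_W)^{-1}$. Thus $\varphi(R_W/\sqrt N)=F(H)$ for a smooth, compactly supported function $F$ on Hermitian matrices.

We replace the rows one at a time. Let $G'$ and $H'$ be the matrices formed without the current row $\mathbf x^*$. We work on the event $\|G'\|\le C$. It is independent of that row, and by Lemma A.1 it fails with exponentially small probability. With $E_W$ the coordinate embedding of the window, put
$$
B=QG'Q^*,\qquad U=QG'E_W,\qquad q=\frac{\mathbf x^*B\mathbf x}N,\qquad m=\frac{\operatorname{tr}B}N,\qquad \delta=q-m .
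$$
The Sherman–Morrison formula gives
$$
H=H'-D,\qquad D=\frac{U^*\mathbf x\mathbf x^*U}{N(1+q)} .
$$

### B.1. Reduction to bounded entries

By Tchakaloff's theorem [23], there is a finitely supported variable $\tilde x$ with the same mixed moments as $x$ up to order four. Put $z=\mathbf x/\sqrt N$. Let $f(z)$ have bounded derivatives up to order five in each single coordinate, and let $u,v$ be bounded vectors. We claim that replacing the entries $x$ by $\tilde x$ changes
$$
\mathbb Ef(z)\ \text{ by }O(\eta_N/N),\qquad\qquad \mathbb E\big[(u^*z)(z^*v)f(z)\big]\ \text{ by }O(\eta_N/N^2). \tag{B.1}
$$

To see this, replace one entry $z_\alpha$ at a time. For $r\le4$, the remainder of the Taylor polynomial of $f$ of degree $r$ in $z_\alpha$ is $O(|z_\alpha|^r\min(1,|z_\alpha|))$. The case $r=4$ gives the first claim.

For the second claim, write $u^*z=a_1+\bar u_\alpha z_\alpha$ and $z^*v=a_2+v_\alpha\bar z_\alpha$. The $a_i$ are independent of $z_\alpha$, and $\mathbb E|a_i|^2\le C/N$. Using $r=4,3,2$, we see that the function is a polynomial of degree four in $z_\alpha,\bar z_\alpha$, up to an error
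$$
C\big(|a_1|^2+|a_2|^2+|u_\alpha|^2+|v_\alpha|^2\big)\,|z_\alpha|^4\min(1,|z_\alpha|).
$$
Summing the expectations over $\alpha$ proves (B.1).

Now put $\zeta=G'^{1/2}Q^*z$. Then $q=|\zeta|^2$, and $D$ is a bounded linear image of $\zeta\zeta^*/(1+|\zeta|^2)$. This function and $1/(1+|\zeta|^2)$ have directional derivatives of each order bounded independently of the dimension. Hence
$$
F(H'-D)-F(H')=-\int_0^1F'(H'-sD)[D]\,ds
$$
is a bounded sum of functions of the second type in (B.1). Replacing all $N$ rows changes $\mathbb EF(H)$ by $O(\eta_N/N)$.

We record a second consequence of (B.1). Take for $f$ a smooth function of $\delta$ that is comparable to $\min(1,\delta^4)$ and constant for $|\delta|\ge1$. Bounded entries satisfy $\mathbb E\delta^4\le C/N^2$. So the original entries satisfy
$$
\mathbb E\min(1,\delta^4)\le C\eta_N/N . \tag{B.2}
$$

### B.2. Comparison with Gaussian entries

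Now every row has either Gaussian entries or entries distributed as $\tilde x$. Put $g=N/(N-b)$. For unit vectors $u,v$ and each fixed $r$, we claim that
$$
\|u^*G'v-g\,u^*v\|_{L^r}\le CN^{-1/2},\qquad |\mathbb E\,u^*G'^2v-g^3u^*v|\le CN^{-1/2}, \tag{B.3}
$$
with expectations restricted to the event $\|G'\|\le C$.

To prove this, drop the prime and add $N^{-10}I$ to $S$. Then all moments of $\|G\|$ are bounded, and the terms coming from the addition are of lower order. Let $G^{(i)}$ omit row $i$, and put $q_i=y_i^*G^{(i)}y_i/N$. The moment bound for quadratic forms gives $q_i=m+O(N^{-1/2})$ in $L^r$. Together with $\sum_iq_i/(1+q_i)=b+o(1)$, this yields $1/(1+q_i)=1/g+O(N^{-1/2})$ in $L^r$.

Removing a row changes $Gu$ by $O(N^{-1/2})$ and $u^*Gv$ by $O(1/N)$ in $L^r$. By Burkholder's inequality, $u^*Gv$ fluctuates by $O(N^{-1/2})$. Finally, take expectations in
$$
GS=\frac1N\sum_i\frac{G^{(i)}y_iy_i^*}{1+q_i},\qquad GSG=\frac1N\sum_i\frac{G^{(i)}y_iy_i^*G^{(i)}}{(1+q_i)^2}.
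$$
Up to $O(N^{-1/2})$, this gives $u^*v=\mathbb Eu^*Gv/g$ and $\mathbb Eu^*Gv=\mathbb Eu^*G^2v/g^2$. This proves (B.3).

Since $gb/N=g-1$, (B.3) and a union bound show that the bounded variable
$$
e=\|H'-gI\|+\max_\alpha|B_{\alpha\alpha}-(g-1)|+\max_{\alpha,j}|U_{\alpha j}|+\frac{\|\mathbf 1^*U\|}{\sqrt N}
$$
satisfies $\mathbb Ee\le C(\Delta(Q)+N^{-1/4})$. Note also that $1+m=g+O(e)$.

Let $\partial$ denote the expectation over the current row with entries $\tilde x$, minus the same expectation with Gaussian entries. Taylor's formula gives
$$
\partial F(H'-D)=-F'(H')[\partial D]+\tfrac12\,\partial F''(H')[D,D]+O(N^{-3}). \tag{B.4}
$$
In the quadratic term we replace $q$ by $m$, at a cost $O(N^{-5/2})$. The fourth moments of $U^*\mathbf x$ under the two laws differ by $O(\sum_{\alpha,j}|U_{\alpha j}|^4)=O(e^2)$. So this term is $O((e+N^{-1/2})/N^2)$.

For the linear term, let $u=Uv$ with $|v|=1$, and put $w=u^*\mathbf x$. Then
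$$
\mathbb E\frac{|w|^2}{1+q}=\frac{|u|^2}{1+m}-\frac{\mathbb E|w|^2\delta}{(1+m)^2}+\frac{\mathbb E|w|^2\delta^2}{(1+m)^3}+O(N^{-3/2}).
$$
The covariance formula for quadratic forms gives
$$
\partial(|w|^2\delta)=\frac\kappa N\sum_\alpha|u_\alpha|^2B_{\alpha\alpha}=\frac{\kappa(g-1)|u|^2+O(e)}N,
$$
$$
\partial(\delta^2)=\frac\kappa{N^2}\sum_\alpha B_{\alpha\alpha}^2=\frac{\kappa(g-1)^2+O(e)}N .
$$

Next, $N^2(\mathbb E|w|^2\delta^2-|u|^2\mathbb E\delta^2)$ is the joint cumulant of the three quadratic forms with matrices $uu^*,B,B$. It is a sum over the connected partitions of their six indices into blocks of size at least two.

- The types $(2,2,2)$, $(4,2)$ and $(6)$ contribute $O(1)$. They are traces or diagonal sums containing the bounded rank-one matrix $uu^*$.
- Up to transposition, type $(3,3)$ gives three sums. The first is at most $\sum|u_\alpha||u_{\alpha'}||B_{\alpha\alpha'}|^2=O(1)$. The second is $\sum|u_\alpha|^2B_{\alpha\alpha'}B_{\alpha'\alpha'}=O(\sqrt N)$. The third is $|\sum u_\alpha B_{\alpha\alpha}|^2=O(Ne^2)$.

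The last bound is where $\mathbf 1^*U$ is needed. Collecting the terms, and using $-(g-1)/g^2+(g-1)^2/g^3=-(g-1)/g^3$, we obtain
$$
\partial D=-\frac{\kappa(g-1)}{g^3N^2}\,U^*U+O\Big(\frac{e+N^{-1/2}}{N^2}\Big).
$$
By (B.3), $\mathbb EU^*U=g^3I+O(N^{-1/2})$. Also $F'(H')=F'(gI)+O(e)$. We sum (B.4) over the $N$ rows and add the error from B.1. With $H^\circ$ the Gaussian version of $H$,
$$
\mathbb EF(H)=\mathbb EF(H^\circ)+\frac{\kappa(g-1)}NF'(gI)[I]+O\Big(\frac{\varepsilon_N+\Delta(Q)}N\Big).
$$
Since $(g-1)/g=b/N$, the first two terms equal $\mathbb EF(e^{\kappa b/N^2}H^\circ)+O(N^{-3/2})$. This proves part 2.

### B.3. The new frame

We return to the original entries. Fix $j\in[a,b]$ with $j\ge1$, and use the notation above with $j$ columns. By Lemma A.1, we may assume that all matrices $G^{(\alpha)}$ are bounded.

The projection $P_j=Q'_{[j]}Q'^*_{[j]}$ has diagonal entries $q_\alpha/(1+q_\alpha)$. Each is within $\min(1,|\delta_\alpha|)+C/N$ of the same number $\operatorname{tr}G/(N+\operatorname{tr}G)$, where $\delta_\alpha$ is the variable $\delta$ for row $\alpha$. Their average is $j/N$. So (B.2) gives
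$$
\mathbb E\max_\alpha|(P_j)_{\alpha\alpha}-j/N|\le C\eta_N^{1/4}.
$$
The columns $v_j'$ of $Q'$ satisfy $|v'_j(\alpha)|^2=(P_j-P_{j-1})_{\alpha\alpha}$. Hence $\mathbb E\|v'_j\|_\infty\le C\eta_N^{1/8}$.

It remains to bound $\mathbf 1^*v'_j$. We have $v'_j(\alpha)=a_\alpha/\sqrt{NG_{jj}}$ with $a_\alpha=y_\alpha^*Ge_j$. Also $1/G_{jj}\le S_{jj}$, $\mathbb ES_{jj}=1$ and $\sum|a_\alpha|^2=NG_{jj}$. By the Cauchy–Schwarz inequality and the exchangeability of the rows,
$$
\big(\mathbb E|\mathbf 1^*v'_j|/\sqrt N\big)^2\le C/N+C\,|\mathbb E[a_1\bar a_2;\Omega]| .
$$
Here $\Omega$ is the event that the inverse $G''$, formed without rows 1 and 2, is bounded.

Now $a_1=y_1^*G^{(1)}e_j/(1+q_1)$. On $\Omega$ we have $\mathbb E|(G^{(1)}-G'')e_j|^2\le C/N$. We also have $\mathbb E\min(1,|q_1-m''|)^4\le C/N$, where $m''=\operatorname{tr}G''/N$. Therefore
$$
a_1=\frac{y_1^*G''e_j}{1+m''}+O(N^{-1/4})\quad\text{in }L^2,
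$$
and likewise for $a_2$. Given $G''$, the two main terms are independent and centered. So $\mathbb E[a_1\bar a_2;\Omega]=O(N^{-1/4})$, and part 1 follows.

### B.4. Unbounded test functions

Put $\omega^2=\varepsilon_N+\Delta(Q)$. Let $\mathcal B$ be the event that $R_W/\sqrt N$ leaves a fixed compact set, chosen to contain a neighbourhood of the matrices $\sqrt{\sigma}\,I$, $1-p\le\sigma\le1$. Part 2, applied to a cutoff, gives $\mathbb P(\mathcal B)\le C\omega^2/N$.

We have $\|R_W\|^2/N\le T:=\sum_{j\in W}|Xv_j|^2/N$, where $\mathbb ET\le C$ and $\operatorname{Var}T\le C/N$. Outside an event of probability $Ce^{-cN}$, the inverse of $R_W/\sqrt N$ is bounded. That exceptional event contributes $N^Ce^{-cN}$, by Lemma A.2 and Hölder's inequality. Hence
$$
\mathbb E[|\varphi|;\mathcal B]\le C\,\mathbb P(\mathcal B)+C\big(\operatorname{Var}T\cdot\mathbb P(\mathcal B)\big)^{1/2}+N^Ce^{-cN}\le C\omega/N .
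$$
The corresponding Gaussian contribution is exponentially small. Applying part 2 to a truncation of $\varphi$ proves part 3. ∎
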